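\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tF}{\widetilde F}
\newcommand{\tH}{\widetilde H}
\newcommand{\tv}{\widetilde v}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[2D Cubic NLS on Both Sides of the Critical Scaling]{The 2D Cubic NLS from Attractive Quantum Many-body Evolution on Both Sides of the Critical Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^2$, with or without a harmonic trap, interacting through $N^{-1}R^{-2}V(x/R)$, where $b_0=-\int V>0$ and $R=R_N\to0$. Let $\kappa\in[0,\infty]$ be the limit of $N^{-1}\ln(1/R)$. For every $\kappa$ other than $\kappa_c=4\pi/b_0$, we prove that asymptotically factorized data with bounded one-body energy follow the cubic NLS with coupling $b_0/(1-\kappa/\kappa_c)$ for as long as its solution exists. The size of $V$ is arbitrary. Below $\kappa_c$ the equation is focusing, and the result contains the theorem of Chen and Holmer. For $\kappa_c<\kappa<\infty$ the equation is \emph{defocusing}, even if $V\le0$. In that range the Hamiltonian has exponentially deep bound states. We show that they are not populated, by approximating the evolution in norm by that of a repulsive gas. At $\kappa=\kappa_c$ the convergence can fail.
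\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dilute Bose gas at very low temperature forms a condensate, in which almost all particles share one wave function. Experiments can tune both the strength and the sign of the interatomic force, so one would like to know which equation governs this wave function when the force is attractive. In two dimensions the expected answer is the focusing cubic nonlinear Schr\"odinger equation (NLS). We determine the answer for every short interaction range apart from one critical exponential scale. Beyond that scale the nonlinearity changes sign.

The state of the system is a symmetric wave function $\psi_N(t)=e^{-itH_N}\psi_N(0)\in L^2_s(\R^{2N})$, where
\begin{equation}\label{eq:H}
H_N=\sum_{j=1}^Nh_j+\sum_{i<j}v(x_i-x_j),\qquad h=-\Delta+\omega^2|x|^2,\qquad v(x)=\frac1{NR^2}V\Big(\frac xR\Big).
\end{equation}
Here $\omega\in\R$ may be zero, and $R=R_N\to0$ is the range of the interaction. The customary choice is $R=N^{-\beta}$. We assume that $V$ is real, even and measurable, that
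\begin{equation}\label{eq:V}
|V(x)|\le C(1+|x|)^{-6},\qquad b_0:=-\int_{\R^2}V>0,
\end{equation}
and that the limit
\[
\kappa=\lim_{N\to\infty}N^{-1}\ln(1/R_N)\in[0,\infty]
\]
exists. The last condition always holds along a subsequence.

The role of $\kappa$ can be read off from the two-body problem. For $|x|\gg R$, the solution of $(-2\Delta+v)f=0$ is close to $1-\frac{b_0}{4\pi N}\ln(|x|/R)$. It vanishes at the scattering length $a\approx Re^{4\pi N/b_0}$. This length is exponentially large if $\kappa<\kappa_c:=4\pi/b_0$, and exponentially small if $\kappa>\kappa_c$. Normalizing $f$ at distances of order one suggests the equation
\begin{equation}\label{eq:NLS}
i\partial_t\phi=h\phi-b|\phi|^2\phi,\qquad \phi(0)=\phi_0,\qquad b=\frac{b_0}{1-\kappa/\kappa_c},
\end{equation}
with $b=0$ if $\kappa=\infty$. Logarithmically running couplings of this kind are familiar in physics \cite{HS}.

Let $S=(1+h)^{1/2}$, and let $\Sigma$ be its domain. For $\phi_0\in\Sigma$ with $\|\phi_0\|_{L^2}=1$, equation \eqref{eq:NLS} has a unique maximal solution
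\[
\phi\in C([0,T_*);\Sigma)\cap L^4_{loc}([0,T_*);W^{1,4}),
\]
and it conserves mass and energy \cite{Carles,Caz}. One has $T_*=\infty$ if $b<2/C_{gn}^4$, where $C_{gn}$ is the best constant in $\|\phi\|_{L^4}\le C_{gn}\|\phi\|_{L^2}^{1/2}\|\nabla\phi\|_{L^2}^{1/2}$. We write $\gamma_N^{(k)}(t)$ for the partial trace of $|\psi_N(t)\rangle\langle\psi_N(t)|$ over the last $N-k$ particles.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume \eqref{eq:V} and $\kappa\in[0,\infty]\setminus\{\kappa_c\}$. Suppose that
\begin{itemize}
\item[(a)] $\|\psi_N(0)\|_{L^2}=1$;
\item[(b)] $\Tr\big|\gamma_N^{(1)}(0)-|\phi_0\rangle\langle\phi_0|\big|\to0$ for some $\phi_0\in\Sigma$;
\item[(c)] $\sup_N\|S_1\psi_N(0)\|_{L^2}<\infty$.
\end{itemize}
Let $\phi$ solve \eqref{eq:NLS}. Then for every $T<T_*$ and every $k\ge1$,
\[
\lim_{N\to\infty}\ \sup_{0\le t\le T}\Tr\Big|\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big|=0.
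\]
In particular, for $\kappa_c<\kappa<\infty$ the limit is the defocusing NLS, and $T$ is arbitrary.
\end{theorem}

The first derivation of the 2D focusing NLS is due to Chen and Holmer \cite[Theorem 1.1]{CH}. They take a Schwartz potential $V\le0$ with $b_0<2/C_{gn}^4$, a trap $\omega\ne0$, and $R=N^{-\beta}$ with $\beta<1/6$. Their data satisfy (a), (b) and $\langle\psi_N(0),H_N\psi_N(0)\rangle\le CN$. This bound implies (c) by their stability estimate \cite[Theorem 2.1]{CH}, so Theorem \ref{thm:main} contains their result.

The range of $\beta$ was later enlarged in \cite{LNR,JP}, and to $\beta<1$ by Nam and Napi\'orkowski \cite{NN}. Bo{\ss}mann, Dietze and Nam \cite{BDN} reached $\beta<3/2$ for potentials of any size, up to the blow-up time. Junge and Visconti \cite{JV} proved stability for $R=\exp(-N^\alpha)$ with $\alpha<1$. Using this, Reichmann \cite{Rei} treated the dynamics for all $\beta>0$ and for $\alpha<1/4$, provided $\int V_-<2/C_{gn}^4$. The papers \cite{NN,BDN,Rei} give norm approximations, for smooth $\phi_0$ and a bounded expected number of excited particles. All of these results have $\kappa=0$. Exponential scaling was treated for nonnegative potentials by Jeblick, Leopold and Pickl \cite{JLP}.

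The main difficulty in Theorem \ref{thm:main} is the range $\kappa>\kappa_c$. There two particles already bind with an exponentially large energy, of order $a^{-2}$ \cite{Simon}; see \cite{FS} for larger clusters. So $H_N\ge-CN$ fails even on states that are almost completely condensed, and conservation of energy gives no a priori bound. We replace it with the following comparison.

\begin{theorem}\label{thm:comp}
Assume \eqref{eq:V} and $\kappa>\kappa_c$. Let $\tH_N$ be the Hamiltonian \eqref{eq:H} with $v$ replaced by the potential $\tv\ge0$ of \eqref{eq:tv}, which has the same scattering length. For each $\Lambda\ge1$ there is $C_\Lambda$ such that, for large $N$,
\[
\big\|e^{-itH_N}\psi-e^{-it\tH_N}\psi\big\|_{L^2}\le C_\Lambda(1+|t|)N^{-1/5}\|\psi\|_{L^2}
\]
for all $t\in\R$ and all $\psi\in L^2_s(\R^{2N})$ with $\psi=\one(\tH_N\le\Lambda N)\psi$.
\end{theorem}

No spectral assumption on the three-body problem is needed here. The proof cuts off triple collisions. These have codimension four, so the $L^2$ error of a cutoff does not decrease with its radius, and there are about $N^3$ triples. What makes the error small is that the repulsive wave function is suppressed by almost $N^{-3}$ at a triple collision. The corresponding $\ln^3$ law for three bosons in the plane is known in physics \cite{HH,LYT}. We prove a version of it for $N$ particles by the maximum principle.

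The value $\kappa_c$ must be excluded from Theorem \ref{thm:main}.

\begin{proposition}\label{prop:crit}
Assume \eqref{eq:V}, and let $\psi_N(0)=\phi_0^{\otimes N}$ with $\phi_0$ a normalized Schwartz function. There are a sequence $R_N$ with $\kappa=\kappa_c$ and times $t_N\to0$ such that
\[
\liminf_{N\to\infty}\Tr\big|\gamma_N^{(1)}(t_N)-|\phi_0\rangle\langle\phi_0|\big|>0.
\]
Hence $\gamma_N^{(1)}$ does not converge locally uniformly to any continuous curve.
\end{proposition}

We do not determine the behavior of every individual sequence with $\kappa=\kappa_c$.

\subsection{Organization of the paper}
In \S\ref{sec:energy} we prove stability and energy estimates near the condensate for $\kappa<\kappa_c$. Restricting stability to states with few excitations is an idea of \cite{NN,BDN}. Our proof uses a ground state substitution, as in the many-particle Hardy inequalities of \cite{HHLT}. In \S\ref{sec:comp} we prove Theorem \ref{thm:comp}. In \S\ref{sec:der} we derive the NLS from $H_N$ when $\kappa<\kappa_c$ and from $\tH_N$ when $\kappa>\kappa_c$. We use Pickl's counting method \cite{Pickl} with a logarithmic weight. Trading a singular potential for a soft one by means of the scattering solution goes back to Dyson \cite{Dyson}; see \cite{JLP} for the 2D dynamics. Truncating the energy of the data follows \cite{ESY,CH}.

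Throughout, $N$ is large, $\|\cdot\|$ is the $L^2$ norm, $x_{ij}=x_i-x_j$ and $\xi_{ij}=\xi(x_{ij})$. We fix a smooth radial function $0\le\chi\le1$ on $\R^2$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$, and set $\chi_r=\chi(\cdot/r)$.

\section{Stability of Matter and Energy Estimates below the Critical Scaling}\label{sec:energy}

We use the following standard inequalities, and their versions with the indices $1,2$ exchanged:
\begin{gather}
\|\xi_{12}\Phi\|\le C_p\|\xi\|_{L^p}\|S_1\Phi\|\quad(p>2),\qquad
|\langle\Phi,\xi_{12}\Phi'\rangle|\le C\|\xi\|_{L^{4/3}}\|S_1\Phi\|\|S_1\Phi'\|,\label{eq:sob}\\
|x_{12}|^{-1}\le CS_1,\qquad |\xi_{12}|\le C\|\xi\|_{L^1}S_1^2S_2^2.\label{eq:hardy}
\end{gather}
The first two are H\"older's and Sobolev's inequalities. The third follows from $|x|^{-1}\le C(-\Delta)^{1/2}$ on $\R^2$ \cite{Herbst}. The fourth follows by Fourier transform from the bound $\sup_P\int(1+|k|^2)^{-1}(1+|P-k|^2)^{-1}dk<\infty$.

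\subsection{The Two-body Problem}

\begin{lemma}\label{lem:f}
Assume \eqref{eq:V}. There is a real even solution $f$ of $(-2\Delta+v)f=0$ such that $b_N:=-N\int vf=b_0+O(N^{-1})$ and
\[
\Big|f(x)-1+\frac{b_N}{4\pi N}\ln\Big(1+\frac{|x|}R\Big)\Big|\le\frac CN,\qquad|\nabla f(x)|\le\frac C{N(|x|+R)}.
\]
For $|x|\ge R$, the remainder $f_1=f-1+\frac{b_N}{4\pi N}\ln(|x|/R)$ obeys $|f_1|+|x||\nabla f_1|\le CR/(N|x|)$.
\end{lemma}

\begin{proof}
By scaling, take $R=1$. The equation $f=1+(4\pi N)^{-1}\ln|\cdot|*(Vf)$ is a contraction on real even functions with norm $\sup|f|/\ln(2+|x|)$. Its solution satisfies $|f-1|\le CN^{-1}\ln(2+|x|)$. This gives $b_N=b_0+O(N^{-1})$ and $|Vf|\le C(1+|x|)^{-5}$. The bounds for $|x|\le1$ follow at once. For $|x|\ge1$, write
\[
f_1(x)=\frac1{4\pi N}\int\ln\frac{|x-y|}{|x|}\,(Vf)(y)\,dy.
\]
On $|y|\le|x|/2$ the logarithm is $O(|y|/|x|)$ and its gradient is $O(|y|/|x|^2)$. The remaining region contributes $O(|x|^{-3})$ to the integral and $O(|x|^{-4})$ to its gradient.
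\end{proof}

We next describe how to soften a potential $v$ at a scale $r$. Suppose that $(-2\Delta+v)g=0$ and
\begin{equation}\label{eq:g}
\begin{gathered}
0<g\le C,\quad|\nabla g|\le\frac C{N|x|}\quad(|x|\le r),\qquad|g-1|\le\frac CN\quad(r/2\le|x|\le r),\\
N|v|\le Cr^2|x|^{-4}\quad(|x|\ge r/2).
\end{gathered}
\end{equation}
Put $\zeta=\chi_r(1-g)$ and $w=(-2\Delta+v)(1-\zeta)$. Then
\[
w=(1-\chi_r)v-4\nabla\chi_r\cdot\nabla g+2(1-g)\Delta\chi_r,
\]
and therefore
\begin{equation}\label{eq:w}
\begin{gathered}
|\zeta|+N|x||\nabla\zeta|\le C\one_{|x|\le r},\qquad N|w|\le Cr^{-2}(1+|x|/r)^{-4},\\
\int w=\int vg+\int(1-\chi_r)v(1-g).
\end{gathered}
\end{equation}

Now let $\kappa<\kappa_c$ and $\max(R,N^{-20})\le r\le1$. The number $c_r=1-\frac{b_N}{4\pi N}\ln(1+r/R)$ tends to $1-\kappa/\kappa_c>0$, uniformly in $r$. By Lemma \ref{lem:f}, the function $g=f/c_r$ satisfies \eqref{eq:g}, and $1-\zeta\ge c>0$. The constants do not depend on $r$. If also $R/r\to0$, then the last integral in \eqref{eq:w} is $o(1/N)$, so
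\begin{equation}\label{eq:intw}
N\int w=-b_N/c_r+o(1)\longrightarrow-b.
\end{equation}

\subsection{Stability of Matter near the Condensate}
For a normalized $\phi\in\Sigma$, set
\[
p=|\phi\rangle\langle\phi|,\qquad q=1-p,\qquad\cN=\sum_{j=1}^Nq_j,\qquad\Pi_K=\one(\cN\le K),\qquad\Psi_k=\one(\cN=k)\Psi.
\]
In the rest of this section, constants may depend on an upper bound for $\|S\phi\|$.

Let $B$ be a function of $(q_1,\dots,q_N)$ with $|B|\le1$. For $i\ne j$ we can write $B=B_0+p_iB_1+p_jB_2+p_ip_jB_3$, where the $B_l$ are bounded by $4$ and do not act on $x_i,x_j$. Hence
\begin{equation}\label{eq:B}
\begin{gathered}
\|S_jB\Psi\|\le C\|S_j\Psi\|,\qquad\|S_iS_jB\Psi\|\le C\|S_iS_j\Psi\|,\\
\||v_{ij}|^{1/2}B\Psi\|\le C\||v_{ij}|^{1/2}\Psi\|+C\|v\|_{L^1}^{1/2}\|\phi\|_{L^\infty}\|\Psi\|.
\end{gathered}
\end{equation}
Taking $B=\sum_k\pm\one(\cN=k)$ and averaging over the signs gives
\begin{equation}\label{eq:orth}
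\sum_k\|S_1\Psi_k\|^2\le C\|S_1\Psi\|^2.
\end{equation}
Finally, put $e(\Psi)=\|S_1\Psi\|^2+N\||v_{12}|^{1/2}\Psi\|^2$.

\begin{theorem}[Stability near the condensate]\label{thm:stab}
Let $\kappa<\kappa_c$. There are $\delta,c,C>0$ such that every symmetric $\Psi=\Pi_{\delta N}\Psi$ satisfies
\[
\langle\Psi,H_N\Psi\rangle\ge cNe(\Psi)-CN\|\Psi\|^2.
\]
\end{theorem}

\begin{proof}
Fix $\eta>0$ so small that $V'=(1+\eta)(V-\eta|V|)$ still satisfies $-\kappa\int V'<4\pi$. Let $v',\zeta,w$ be the functions above for $V'$ and a fixed $r\in(0,1]$. Set $P=\prod_{i<j}(1-\zeta_{ij})>0$ and $Y=|x|^{-1}\one_{|x|\le r}$. By \eqref{eq:w},
\[
-\frac{\Delta P}P\ge-\sum_{i<j}v'_{ij}-CNr^{-2}-\frac C{N^2}\sum_{i,j,k\text{ distinct}}Y_{ij}Y_{ik}.
\]
Since $\|\nabla\Psi\|^2\ge\int(-\Delta P/P)|\Psi|^2$, we obtain
\begin{equation}\label{eq:gsr}
\|\nabla\Psi\|^2+\sum_{i<j}\langle\Psi,v'_{ij}\Psi\rangle\ge-CNr^{-2}\|\Psi\|^2-CN\langle\Psi,Y_{12}Y_{13}\Psi\rangle.
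\end{equation}

For fixed $x_1$, the bounds \eqref{eq:sob} and \eqref{eq:hardy} give
\[
Y_{12}\le2p_2Y_{12}p_2+2q_2Y_{12}q_2\le C(r^{1/2}+q_2S_2q_2).
\]
The same holds with $3$ in place of $2$. The two inequalities act on different variables, so we may multiply them. By symmetry and $\cN\le\delta N$,
\[
\langle\Psi,q_2q_3S_2S_3q_2q_3\Psi\rangle\le\|q_3S_2q_2\Psi\|^2\le\delta\|S_2q_2\Psi\|^2.
\]
Thus $\langle\Psi,Y_{12}Y_{13}\Psi\rangle\le C(r^{1/2}+\delta)\|S_1\Psi\|^2$. To conclude, insert \eqref{eq:gsr} into
\[
H_N\ge\frac1{1+\eta}\Big(-\Delta+\sum_{i<j}v'_{ij}\Big)+\frac\eta{1+\eta}\sum_jh_j+\eta\sum_{i<j}|v_{ij}|
\]
and take $r$ and $\delta$ small.
\end{proof}

\subsection{The Energy Estimate}
The next estimate needs no stability far from the condensate. This is why $b$ may exceed $2/C_{gn}^4$.

\begin{theorem}\label{thm:energy}
Let $\kappa<\kappa_c$ and $\Lambda\ge1$, and let $\delta$ be as in Theorem \ref{thm:stab}. If $\Psi$ is symmetric, $\|\Psi\|\le1$ and $\|H_N\Psi\|\le\Lambda N$, then $e(\Pi_{\delta N/2}\Psi)\le C\Lambda$.
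\end{theorem}

\begin{proof}
For an integer $K\le\delta N$, put $\Phi=\Pi_K\Psi$ and $\Xi=(\Pi_{K+2}-\Pi_K)\Psi$. The Hamiltonian changes $\cN$ by at most $2$, so $\langle\Phi,H_N\Phi\rangle=\langle\Phi,H_N\Psi\rangle-\langle\Phi,H_N\Xi\rangle$. Counting excitations among the particles on which $h_1$ and $v_{12}$ do not act, we find
\[
\langle\Phi,H_N\Xi\rangle=N\langle p_1\Phi,h_1\Xi\rangle+\tfrac12N(N-1)\langle(p_1+q_1p_2)\Phi,v_{12}\Xi\rangle.
\]
Since $N|v|*|\phi|^2$ is bounded in $L^2$, the Gagliardo--Nirenberg inequality gives
\[
N\||v_{12}|^{1/2}p_1\Phi\|^2\le C\|\Phi\|\|S_2\Phi\|,
\]
and likewise for $q_1p_2\Phi$. Hence $|\langle\Phi,H_N\Xi\rangle|\le CN(1+e(\Phi))^{1/4}e(\Xi)^{1/2}$.

With $z_K=1+e(\Pi_K\Psi)$, Theorem \ref{thm:stab} now yields
\[
z_K\le C\Lambda+Cz_K^{1/4}\big(z_K^{1/2}+z_{K+2}^{1/2}\big).
\]
By Young's inequality, $y_K=\max(1,z_K/\Lambda)$ satisfies $y_K\le Cy_{K+2}^{2/3}$. On the other hand, $\|S_1\Psi\|^2\le C(\Lambda+R^{-2})$ and \eqref{eq:B} give $y_K\le CR^{-2}\le e^{CN}$ for every $K$. Iterating $\lfloor\delta N/4\rfloor$ times from $K=\lfloor\delta N/2\rfloor$, we get
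\[
y_K\le C^3\exp\big(CN(2/3)^{\lfloor\delta N/4\rfloor}\big)\le C'.\qedhere
\]
\end{proof}

\section{Comparison with a Repulsive Gas above the Critical Scaling}\label{sec:comp}

\subsection{The Repulsive Potential}
In this section $\kappa>\kappa_c$. With $f$ and $b_N$ from Lemma \ref{lem:f}, define
\[
a=R\,e^{4\pi N/b_N},\qquad F=-\frac{4\pi N}{b_N}f.
\]
Then $N^{-1}\ln(1/a)\to\kappa-\kappa_c>0$ and $cN\le\ln(a/R)\le CN$.

Let $\sigma$ be a smooth radial probability density supported in the unit disc. Let $M$ be a large constant, to be fixed in Lemmas \ref{lem:triple} and \ref{lem:pair}. Set
\begin{equation}\label{eq:tv}
s=e^Ma,\qquad\sigma_s=s^{-2}\sigma(\cdot/s),\qquad\tF=\sigma_s*\ln(|\cdot|/a),\qquad\tv=4\pi\sigma_s/\tF.
\end{equation}
By Newton's theorem, $\tF=\ln(|x|/a)$ for $|x|\ge s$. With constants independent of $M$,
\begin{equation}\label{eq:tF}
\Big|\tF-\ln\frac{|x|+s}a\Big|\le C,\qquad|\nabla\tF|\le\frac C{|x|+s}.
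\end{equation}
So $\tF\ge M/2\ge1$. The potential $\tv$ is smooth, nonnegative and supported in $|x|\le s$, and $(-2\Delta+\tv)\tF=0$. By Lemma \ref{lem:f} and \eqref{eq:tF}, the ratio $u=F/\tF$ satisfies
\begin{equation}\label{eq:u}
\begin{aligned}
|u|+(|x|+R)\tF|\nabla u|&\le CN&&(|x|\le s),\\
|u-1|+|x|\tF|\nabla u|&\le CR/|x|&&(|x|\ge s).
\end{aligned}
\end{equation}

\subsection{Estimates near Collisions}
Let $E=\Lambda N$, and let $\psi=\one(\tH_N\le E)\psi$ be symmetric and normalized. It lies in the domain of every power of $\tH_N$, so all its derivatives are in $L^2$. We write $X\prec Y$ for $X\le C_\Lambda N^CY$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$. Put
\[
\ell=s\exp(\ln^2N).
\]
Then $\ell$, $R/s$ and all positive powers of $s/\ell$ are negligible.

A \emph{forest} is a set of pairs of indices that contains no cycle. For a forest $\cF$, let
\[
\Omega_\cF(\lambda)=\{|x_{ij}|\le\lambda\text{ for all }ij\in\cF\}.
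\]

\begin{lemma}\label{lem:basic}
Let $\cF$ be a forest with $n\le3$ pairs. Denote by $\|\cdot\|_z$ the $L^2$ norm on the affine subspace where $(x_{ij})_{ij\in\cF}=z\in\R^{2n}$. Then
\begin{gather}
\sup_z\big(\|\psi\|_z+E^{-1}\|\tH_N\psi\|_z\big)\le CE^{n/2},\label{eq:sup}\\
\|\one_{\Omega_\cF(\lambda)}\nabla\psi\|\le C\lambda^{-1}\|\one_{\Omega_\cF(2\lambda)}\psi\|+C\lambda\|\one_{\Omega_\cF(2\lambda)}\tH_N\psi\|.\label{eq:cacc}
\end{gather}
In particular, for $0<\lambda\le2$,
\begin{equation}\label{eq:basic}
\|\one_{\Omega_\cF(\lambda)}\psi\|+\lambda\|\one_{\Omega_\cF(\lambda)}\nabla\psi\|\prec\lambda^n.
\end{equation}
\end{lemma}

\begin{proof}
Write $\psi=e^{-\tH_N/E}\psi'$ with $\|\psi'\|\le e$. All potentials in $\tH_N$ are nonnegative, so Trotter's formula gives $|\psi|\le e^{\Delta/E}|\psi'|$. The heat flow along the affine subspace is a contraction. The heat kernel in the $2n$ orthogonal directions has $L^2$ norm $CE^{n/2}$. This proves \eqref{eq:sup} for $\psi$, and the same argument applies to $E^{-1}\tH_N\psi$.

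For \eqref{eq:cacc}, take $\xi=\prod_{ij\in\cF}\chi_{2\lambda}(x_{ij})$ in
\[
\re\langle\xi^2\psi,\tH_N\psi\rangle\ge\|\xi\nabla\psi\|^2-2\|\psi\nabla\xi\|\,\|\xi\nabla\psi\|.\qedhere
\]
\end{proof}

The next lemma is the source of the gain in Theorem \ref{thm:comp}.

\begin{lemma}[Triple collisions]\label{lem:triple}
Let $y\in\R^4$ be orthonormal relative coordinates for $x_1,x_2,x_3$, so that $|y|^2=\frac13\sum_{i<j\le3}|x_{ij}|^2$. Let $m(y)$ be the $L^2$ norm of $\psi$ in the other variables. If $M$ is large enough, then
\[
m(y)\le CE\Big(\frac{\ln^2N}N\Big)^{11/4}\qquad\text{for }|y|\le20\ell.
\]
\end{lemma}

\begin{proof}
Let $\mathcal V=\tv_{12}+\tv_{13}+\tv_{23}$. For each $y$, the operator $\tH_N+\Delta_y-\mathcal V$ is nonnegative in the other variables. So by \eqref{eq:sup},
\[
\tfrac12\Delta m^2\ge\|\nabla_y\psi(y,\cdot)\|^2+\mathcal Vm^2-CE^2m.
\]
Where $m>0$ we have $|\nabla m|\le\|\nabla_y\psi(y,\cdot)\|$. Therefore
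\begin{equation}\label{eq:sub}
(-\Delta+\mathcal V)m\le CE^2\quad\text{where }m>0,\qquad m\le CE.
\end{equation}

We construct a supersolution. Put
\[
L=\tfrac12\ln\frac{|y|^2+s^2}{a^2}\ge M,\qquad G=\tF_{12}+\tF_{13}+\tF_{23}-\tfrac{39}{20}L,\qquad Z=L^{7/4}G.
\]
By \eqref{eq:tF}, each $\tF_{ij}$ is at most $L+C$. The two that belong to the longer sides of the triangle are at least $L-C$. If $|x_{12}|\le s$, then $\tF_{13},\tF_{23}\ge L-C$, and similarly for the other pairs. Hence, for large $M$,
\[
\tfrac1{40}L\le G\le\tfrac{21}{20}L+C,\qquad G\ge\tF_{ij}\ \text{ on the support of }\tv_{ij}.
\]
We also have $\Delta_y\tF_{ij}=\tv_{ij}\tF_{ij}$ and $|y\cdot\nabla_y\tF_{ij}|\le C$. A direct computation gives
\[
\Delta L\ge\frac2{|y|^2+s^2},\qquad|\nabla L|^2+|\nabla L\cdot\nabla G|\le C\Delta L.
\]
It follows that
\[
\Delta Z\le\mathcal VZ+L^{7/4}\Delta L\Big(-\frac{39}{20}+\frac74\cdot\frac{21}{20}+\frac CL\Big).
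\]
The bracket equals $-\frac9{80}+\frac CL$, which is at most $-\frac1{20}$ for large $M$.

Thus $(-\Delta+\mathcal V)Z\ge c/a$ in the ball $|y|\le\sqrt a$, and $Z\ge c(\ln\frac1a)^{11/4}$ on its boundary. Since $\ln\frac1a\ge cN$, we have $a^{-1}(\ln\frac1a)^{-11/4}\gg E$. By \eqref{eq:sub}, for a large constant $C'$ the function
\[
m-C'E\big(\ln\tfrac1a\big)^{-11/4}Z
\]
is negative on the boundary and has no positive interior maximum. So it is nonpositive in the ball. Finally, $Z\le C(\ln^2N)^{11/4}$ for $|y|\le20\ell$.
\end{proof}

For a pair collision we use the coordinates $x=x_{12}$ and $y=(\frac{x_1+x_2}{\sqrt2},x_3,\dots,x_N)$. Put
\[
d=|x|+s,\qquad\rho(y)=\min\Big(1,\ \min_{k\ge3}\Big|x_k-\frac{x_1+x_2}2\Big|\Big),\qquad\Phi=\frac\psi{\tF(x)},\qquad D=\nabla_x\Phi.
\]

\begin{lemma}[Pair collisions]\label{lem:pair}
If $M$ is large enough, there is $\theta\in(0,\frac12)$ such that, with $\mu=(\min(\rho,\ell)/d)^\theta$,
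\begin{align}
\|\one_{\{\lambda\le d\le2\lambda,\ \rho\le5d\}}D\|&\prec\lambda\qquad(\lambda\ge s),\label{eq:near}\\
\big\|\one_{\{\rho\ge5d\}}\,\mu\,(|x|^{-1}|D|+|\nabla D|)\big\|&\prec1.\label{eq:far}
\end{align}
Here $\nabla$ is the gradient in $(x,y)$.
\end{lemma}

\begin{proof}
We have $|D|\le C(|\nabla\psi|+|\psi|/d)$. If $\lambda<1/10$, the set in \eqref{eq:near} lies in $\bigcup_k\Omega_{\{12,1k\}}(11\lambda)$, and \eqref{eq:basic} applies. If $\lambda\ge1/10$, we use $\|\nabla\psi\|\le E^{1/2}$. This proves \eqref{eq:near}.

On $\{\rho\ge4d\}$, particles $1$ and $2$ do not interact with the others. There
\[
-2\Delta_x\Phi-\Delta_y\Phi+\mathcal W(y)\Phi=4\frac{\nabla\tF}\tF\cdot D+\Gamma,\qquad\Gamma=\frac{\tH_N\psi-\frac12\omega^2|x|^2\psi}\tF,
\]
with a potential $\mathcal W\ge0$. Define the Lipschitz weight $\varpi=\mu\min(1,(\rho/d-4)_+)$. It satisfies
\[
|\nabla\varpi|\le C\theta\,\varpi/d+C\varpi_1,\qquad\varpi_1=\mu d^{-1}\one_{\{4d\le\rho\le5d\}}.
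\]
Multiply the equation by $-\dv_x(\varpi^2\overline D)$ and integrate by parts. The term with $\mathcal W$ is $\int\mathcal W\varpi^2|D|^2\ge0$, and $|\nabla\tF|/\tF\le C/(M|x|)$. Hence
\[
\|\varpi\nabla D\|^2\le C\||\nabla\varpi|D\|\,\|\varpi\nabla D\|+C\Big(\frac1M\Big\|\frac{\varpi D}{|x|}\Big\|+\|\varpi\Gamma\|\Big)\big(\|\varpi\nabla D\|+\||\nabla\varpi|D\|\big).
\]

By bosonic symmetry, $\Phi$ is even in $x$. So $D$ has mean zero on each circle $|x|=\mathrm{const}$, on which $\varpi$ is constant. Wirtinger's inequality gives $\||x|^{-1}\varpi D\|\le\|\varpi\nabla D\|$. For small $\theta$ and $1/M$, we conclude that
\[
\||x|^{-1}\varpi D\|\le\|\varpi\nabla D\|\le C\|\varpi\Gamma\|+C\|\varpi_1D\|.
\]
Since $\varpi\le|x|^{-\theta}\one_{|x|\le1}$, the bound \eqref{eq:sup} gives $\|\varpi\Gamma\|\prec1$. By \eqref{eq:near},
\[
\|\varpi_1D\|\prec\sum_{j\ge0}\min\Big(1,\Big(\frac\ell{2^js}\Big)^\theta\Big)\le C\ln^2N.
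\]
This proves \eqref{eq:far}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:comp}}
Let $\mathcal P$ be the family of forests that consist either of two pairs with a common index or of three disjoint pairs. Fix a smooth function $0\le\chi^0\le1$ with $\chi^0(0)=1$ and $\chi^0=0$ on $[1/2,\infty)$. Define
\[
\Theta=\chi^0\Big(\sum_{\cF\in\mathcal P}\prod_{ij\in\cF}\chi_{2\ell}(x_{ij})\Big),\qquad U=\prod_{i<j}u(x_{ij}),\qquad J=\Theta U.
\]
The function $J$ is symmetric, and $J,\nabla J,\Delta J$ are bounded for fixed $N$. So multiplication by $J$ preserves the common domain of $H_N$ and $\tH_N$. We will show that
\begin{equation}\label{eq:goal}
\|(J-1)\psi\|+\|(H_NJ-J\tH_N)\psi\|\le C_\Lambda N^{-1/4}(\ln N)^{11/2}.
\end{equation}
The same bound then holds for $e^{-it\tH_N}\psi$. The theorem follows by integrating the time derivative of $e^{itH_N}Je^{-it\tH_N}\psi$.

Call a pair $ij$ \emph{tight} if $|x_{ij}|\le s$. On the support of $\Theta$ there are at most two tight pairs, they are disjoint, and $\rho\ge\ell/2$ if $12$ is tight. Denote by $U^{ij}$ and $U^{ij,ik}$ the product $U$ with the indicated factors omitted. By \eqref{eq:u}, all three products are $O(N^2)$ on the support of $\Theta$. Moreover, $|U-1|\le CN^2R/s$ where no pair is tight. Since $\Theta=1$ unless some $|x_{ij}|\le2\ell$, the bound \eqref{eq:basic} shows that $\|(J-1)\psi\|$ is negligible.

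The equations for $F=u\tF$ and $\tF$ give
\[
-2\Delta u+(v-\tv)u=4\nabla u\cdot\nabla\tF/\tF.
\]
Let $D^{ij}$ be the analogue of $D$ for the pair $ij$. Then $(H_NJ-J\tH_N)\psi=T_1+T_2+T_3+T_4$, where
\begin{align*}
T_1&=-4\Theta\sum_{i<j}U^{ij}(\tF\nabla u)_{ij}\cdot D^{ij},&
T_2&=-\Theta\sum_{i,j,k\text{ distinct}}U^{ij,ik}(\nabla u)_{ij}\cdot(\nabla u)_{ik}\,\psi,\\
T_3&=-2(\nabla\Theta\cdot\nabla U)\psi,&
T_4&=-U(2\nabla\Theta\cdot\nabla\psi+\psi\Delta\Theta).
\end{align*}

\subsubsection{Handling the Terms without Derivatives of $\Theta$}
For $T_1$ it suffices to treat the pair $12$. We use \eqref{eq:u} in three regions.
\begin{itemize}
\item Where $|x|\le s$, we have $\rho\ge\ell/2$, $\mu\ge(\ell/4s)^\theta$ and $\tF|\nabla u|\le CN/|x|$. By \eqref{eq:far}, the contribution is $\prec(s/\ell)^\theta$.
\item Where $|x|\ge s$ and $\rho\ge5d$, we have $\mu\ge s/(2|x|)$ and $\tF|\nabla u|\le CR/|x|^2$. By \eqref{eq:far}, the contribution is $\prec R/s$.
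\item Where $|x|\ge s$ and $\rho\le5d$, the bound \eqref{eq:near} gives $\prec\sum_{j\ge0}R/(2^js)=2R/s$.
\end{itemize}
In each summand of $T_2$, one of the two pairs is not tight. So \eqref{eq:sup} and \eqref{eq:u} give
\[
\|T_2\|\prec\|\nabla u\|_{L^2}\|\one_{|x|\ge s}\nabla u\|_{L^2}\prec R/s.
\]
Thus $T_1$ and $T_2$ are negligible.

\subsubsection{Handling the Terms with Derivatives of $\Theta$}
These terms are supported in $\bigcup_{\cF\in\mathcal P}\Omega_\cF(2\ell)$, and $|\nabla^k\Theta|\prec\ell^{-k}$ for $k=1,2$. By symmetry, $(\nabla_i-\nabla_j)\Theta$ vanishes at $x_i=x_j$. Hence
\begin{equation}\label{eq:dTheta}
|(\nabla_i-\nabla_j)\Theta|\prec|x_{ij}|\ell^{-2}.
\end{equation}
Together with \eqref{eq:u}, this gives $|T_3|\prec\ell^{-2}|\psi|$. Where no pair is tight, it gives $|T_3|\prec(R/s)\ell^{-2}|\psi|$. We distinguish three regions.

\emph{Region 1.} This is the union of the sets $\Omega_\cF(2\ell)$ over all forests with three pairs. By \eqref{eq:basic} with $n=3$, the norms of $T_3$ and $T_4$ on it are $\prec\ell$.

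At any other point where $T_3$ or $T_4$ is nonzero, all pairs at distance at most $2\ell$ lie in one triple. At least two pairs of that triple are at such a distance. At such a point, $|\nabla^k\Theta|\le C\ell^{-k}$ with $C$ independent of $N$.

\emph{Region 2.} This consists of the remaining points with a tight pair, which we may take to be $12$. They lie in
\[
\Omega_*=\{|x|\le s,\ \ell/2\le\rho\le5\ell\}.
\]
By \eqref{eq:dTheta},
\[
|T_3|+|T_4|\prec\ell^{-2}|\psi|+s\ell^{-2}|\nabla_x\psi|+\ell^{-1}|\nabla_y\psi|.
\]
Lemma \ref{lem:basic} gives $\|\one_{\Omega_*}\psi\|\prec s\ell$ and $\|\one_{\Omega_*}\nabla\psi\|\prec\ell$. So the first two terms have norm $\prec s/\ell$.

For the third term, note that $|\nabla_y\psi|\le C|\nabla_y\Phi|$ on $\Omega_*$. Let $\Omega_{**}=\{|x|\le\ell/20,\ \ell/2\le\rho\le5\ell\}$. On this set $\rho\ge5d$ and $\mu\ge1$. For fixed $y$, apply H\"older's inequality and the embedding $H^1\subset L^4$ on the disc $|x|\le\ell/20$. With \eqref{eq:basic} and \eqref{eq:far}, we obtain
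\[
\|\one_{\Omega_*}\nabla_y\Phi\|\le C(s/\ell)^{1/2}\big(\|\one_{\Omega_{**}}\nabla_y\Phi\|+\ell\|\one_{\Omega_{**}}\nabla_yD\|\big)\prec(s/\ell)^{1/2}\ell.
\]
So the contribution of Region 2 is negligible.

\emph{Region 3.} Here no pair is tight. The norm of $T_3$ is $\prec R/s$, and $|U|\le2$. Let $\cF=\{12,13\}$. By symmetry and \eqref{eq:cacc}, the squared norm of $T_4$ on this region is at most
\[
CN^3\big(\ell^{-4}\|\one_{\Omega_\cF(8\ell)}\psi\|^2+\|\one_{\Omega_\cF(8\ell)}\tH_N\psi\|^2\big).
\]
The second term is negligible by \eqref{eq:sup}. By Lemma \ref{lem:triple}, the first is at most
\[
CN^3E^2\Big(\frac{\ln^2N}N\Big)^{11/2}=C\Lambda^2N^{-1/2}(\ln N)^{11}.
\]
This proves \eqref{eq:goal}, and with it Theorem \ref{thm:comp}.\qed

\section{Derivation of the 2D Cubic NLS}\label{sec:der}

We treat two cases together.
\begin{itemize}
\item \emph{Case I:} $\kappa<\kappa_c$, and $H=H_N$.
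\item \emph{Case II:} $\kappa>\kappa_c$, and $H=\tH_N$. In this case we write $v$ for $\tv$.
\end{itemize}
In both cases $\|v\|_{L^1}\le C$. Moreover, there are a scale $r\to0$ with $r\ge N^{-40}$ and a real even function $\zeta$ such that $w=v-(-2\Delta+v)\zeta$ satisfies
\begin{equation}\label{eq:soft}
\|\zeta\|_{L^4}+\|\nabla\zeta\|_{L^{4/3}}\le CN^{-10},\qquad N|w|\le Cr^{-2}(1+|x|/r)^{-4},\qquad N\int w\to-b.
\end{equation}
To see this in Case I, take $\zeta=0$ and $r=R$ when $R\ge N^{-40}$. This happens for infinitely many $N$ only if $\kappa=0$, and then $b=b_0$. When $R<N^{-40}$, take $r=N^{-20}$ and use \eqref{eq:w} and \eqref{eq:intw}. In Case II, take $r=N^{-20}$ and $g=\tF/\ln(r/a)$. Then \eqref{eq:g} holds by \eqref{eq:tF}, and \eqref{eq:w} gives
\[
N\int w=\frac{4\pi N}{\ln(r/a)}\longrightarrow\frac{4\pi}{\kappa-\kappa_c}=-b.
\]

Fix $T<T_*$. From now on $p,q,\cN=\cN_t$ refer to $\phi(t)$, and constants may depend on $\sup_{t\le T}\|S\phi(t)\|$. Put $A=1+\|\phi(t)\|_{L^\infty}$. Then $A\in L^4(0,T)$, because $W^{1,4}\subset L^\infty$. Let $\delta$ be as in Theorem \ref{thm:stab} in Case I, and let $\delta=1$ in Case II.

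\subsection{Derivation under a Stronger Energy Condition}

\begin{theorem}\label{thm:count}
Let $\Psi(t)=e^{-itH}\Psi(0)$ be symmetric, with $\|\Psi\|\le1$ and $\|H\Psi\|\le\Lambda N$. For $0<\varepsilon<\delta_1\le\delta/4$, as $N\to\infty$,
\[
\sup_{0\le t\le T}\|\one(\cN_t\ge\delta_1N)\Psi(t)\|^2\le\|\one(\cN_0>\varepsilon N)\Psi(0)\|^2+\frac{C_\Lambda}{\ln(\delta_1/\varepsilon)}+o(1).
\]
\end{theorem}

The proof uses two estimates for the soft potential $W=(N-1)w$.

\begin{lemma}\label{lem:sector}
Let $\Phi,\Phi'$ be symmetric, with $\cN\Phi=k\Phi$ and $\cN\Phi'=(k+2)\Phi'$. Put $n=k/N$. Then
\begin{align}
\||W_{12}|^{1/2}q_1q_2\Phi'\|^2&\le C(n+N^{-1/4})\|S_1\Phi'\|^2,\label{eq:GN}\\
|\langle q_1q_2\Phi',W_{12}p_1p_2\Phi\rangle|&\le CA^2(n+N^{-1/4})\|\Phi\|\|S_1\Phi'\|.\label{eq:pairing}
\end{align}
\end{lemma}

\begin{proof}
Let $X(x)=x/(r^2+|x|^2)$. Then $|W|\le C\dv X$ and $|X|\le|x|^{-1}$. Also $\|X\|_{L^p}\le CN^{1/4}$ for a fixed $p>2$ close to $2$. Put $\overline X=\frac1{N-1}\sum_{j\ge2}q_jX_{1j}q_j$. Integration by parts and symmetry give
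\[
\langle q_1q_2\Phi',(\dv X)_{12}q_1q_2\Phi'\rangle=-2\re\langle\nabla_1q_1\Phi',\overline Xq_1\Phi'\rangle.
\]
Expanding the square and using \eqref{eq:sob} and \eqref{eq:hardy}, we get
\begin{align*}
\|\overline Xq_1\Phi'\|^2&\le\tfrac1{N-1}\|X_{12}q_1q_2\Phi'\|^2+\big\langle q_1q_2q_3\Phi',|x_{12}|^{-1}|x_{13}|^{-1}q_1q_2q_3\Phi'\big\rangle\\
&\le CN^{-1/2}\|S_1\Phi'\|^2+C\|q_1q_3S_2q_2\Phi'\|^2\le C(N^{-1/2}+n^2)\|S_1\Phi'\|^2.
\end{align*}
This proves \eqref{eq:GN}.

For \eqref{eq:pairing}, let $K$ be the operator with kernel $\phi(x)W(x-y)\phi(y)$. Its norm is at most $CA^2$. For a fixed $p>1$ close to $1$, the operator $S^{-1}$ maps $L^p$ to $L^2$, and so
\[
\|S^{-1}K\|_{HS}\le CA\|W\|_{L^p}\le CAN^{1/8}.
\]
Set $Q=(1+N^{-1/2}S_1^2)^{-1/2}$ and $\overline W=\frac1{N-1}\sum_{j\ge2}q_jW_{1j}p_j$. The left side of \eqref{eq:pairing} equals $|\langle Q^{-1}q_1\Phi',Q\overline Wp_1\Phi\rangle|$. The first vector satisfies
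\[
\|Q^{-1}q_1\Phi'\|^2\le(n+CN^{-1/2})\|S_1\Phi'\|^2.
\]
For the second, expand the square:
\begin{align*}
\|Q\overline Wp_1\Phi\|^2&\le\tfrac1{N-1}\|QK\|_{HS}^2\|\Phi\|^2+|\langle QW_{12}p_1p_2q_3\Phi,\,QW_{13}p_1p_3q_2\Phi\rangle|\\
&\le CA^2N^{-1/4}\|\Phi\|^2+\|K\|_{op}^2\|q_2\Phi\|^2\le CA^4(N^{-1/4}+n)\|\Phi\|^2.
\end{align*}
In the second line we wrote $p_1p_2q_3\Phi=\phi(x_1)\phi(x_2)G(x_3,\dots,x_N)$. The inner product is then $\|QK\overline G\|^2$, with $K$ acting on the first argument of $\overline G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $\Psi^\flat=\Pi_{\delta N/2}\Psi$ in Case I, and $\Psi^\flat=\Psi$ in Case II. Put
\[
\cE(\Phi)^2=\sum_j\|S_j\Phi\|^2+\sum_{i<j}\||v_{ij}|^{1/2}\Phi\|^2.
\]
The norm $\|H\Psi\|$ is conserved. So, for all $t\le T$,
\begin{equation}\label{eq:flat}
\cE(\Psi^\flat)^2\le C\Lambda N.
\end{equation}
This follows from Theorem \ref{thm:energy} in Case I, and from $v\ge0$ in Case II.

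Define the weight
\[
m(k)=\min\Big(1,\frac{\ln_+(k/\varepsilon N)}{\ln(\delta_1/\varepsilon)}\Big).
\]
It suffices to show that $\langle\Psi,m(\cN)\Psi\rangle$ varies by at most $C_\Lambda/\ln(\delta_1/\varepsilon)+o(1)$ on $[0,T]$. Let $\cN'=\sum_{j\ge3}q_j$ and
\begin{align*}
B&=m(\cN)-m(\cN'+2)\\
&=p_1p_2\big(m(\cN')-m(\cN'+2)\big)+(p_1q_2+q_1p_2)\big(m(\cN'+1)-m(\cN'+2)\big).
\end{align*}
The projection $p$ is transported by the propagator of $h-b|\phi|^2$. The operator $H-\sum_j(h_j-b|\phi(x_j)|^2)$ is bounded, with a norm that is integrable in time. Hence, for almost every $t$,
\begin{equation}\label{eq:ddt}
\frac d{dt}\langle\Psi,m(\cN)\Psi\rangle=-N\im\Big\langle\Psi,\big((N-1)v_{12}+b|\phi(x_1)|^2+b|\phi(x_2)|^2\big)B\Psi\Big\rangle.
\end{equation}

\emph{Step 1: replacing $v$ by $w$.} The operator $B$ vanishes for $\cN'\ge\delta_1N$, so $B\Psi=B\Psi^\flat$. This vector is the sum of $G=p_1B\Psi^\flat$ and $q_1B\Psi^\flat=p_2q_1B\Psi^\flat$. We treat $G$; the other vector is handled in the same way with $1$ and $2$ exchanged. By \eqref{eq:B} and \eqref{eq:flat}, $\cE(G)\le C_\Lambda AN$.

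Write $\zeta=\zeta_{12}$. The vectors $\zeta G$ and $(v-w)_{12}G$ lie in the range of $\Pi_{\delta_1N+2}$, and $H$ changes $\cN$ by at most $2$. So $\langle H\Psi,\zeta G\rangle$ is the quadratic form of $H$ evaluated on $\Psi^\flat$ and $\zeta G$. Integrating by parts in the terms where a derivative falls on $\zeta$, we obtain
\begin{align*}
\langle\Psi,(v-w)_{12}G\rangle={}&\langle H\Psi,\zeta G\rangle+\langle\Psi^\flat,(\nabla\zeta)_{12}\cdot(\nabla_1-\nabla_2)G\rangle\\
&-\sum_j\big(\langle\nabla_j\Psi^\flat,\zeta\nabla_jG\rangle+\omega^2\langle x_j\Psi^\flat,\zeta x_jG\rangle\big)-\sum_{i<j,\ ij\ne12}\langle\Psi^\flat,v_{ij}\zeta G\rangle.
\end{align*}

We estimate each term by \eqref{eq:sob} and \eqref{eq:soft}. Since $G=p_1G$, a factor $S_1$ acting on $G$ costs only a constant. If the operator acting on $G$ is $\nabla_1$, $x_1$ or $|v_{1j}|^{1/2}$ with $j\ge3$, we apply \eqref{eq:sob} in the variable $x_2$. Otherwise we apply it in $x_1$. In the terms with $v_{ij}$ we put one factor $|v_{ij}|^{1/2}$ on each side, and we use $\||v_{1j}|^{1/2}p_1\|_{op}\le CA$. The result is
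\[
|\langle\Psi,(v-w)_{12}G\rangle|\le CN^{-10}A\big(\|H\Psi\|+N\cE(\Psi^\flat)\big)\cE(G)\le C_\Lambda A^2N^{-7}.
\]
So in \eqref{eq:ddt} we may replace the bracketed multiplication operator by
\[
Z=W_{12}+b|\phi(x_1)|^2+b|\phi(x_2)|^2,
\]
with an error $O(A^2N^{-5})$.

\emph{Step 2: the soft terms.} The operator $Z$ commutes with $\cN'$. On $\{\cN'=k\}$, the coefficients in $B$ vanish unless $\varepsilon N-2<k<\delta_1N$. In that range $n=k/N\ge\varepsilon/2$, and they are bounded by $C/(Nn\ln(\delta_1/\varepsilon))$.

Insert $1=(p_1+q_1)(p_2+q_2)$ to the left of $Z$. The diagonal terms are real. So are the terms that connect $p_1q_2$ with $q_1p_2$, by the symmetry $1\leftrightarrow2$. Therefore
\begin{equation}\label{eq:three}
N|\im\langle\Psi,ZB\Psi\rangle|\le\frac C{\ln(\delta_1/\varepsilon)}\sum_{\varepsilon N-2<k<\delta_1N}\frac{|\mathrm I_k|+|\mathrm{II}_k|+|\mathrm{III}_k|}n,
\end{equation}
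where
\begin{gather*}
\mathrm I_k=\langle q_1p_2\Psi_{k+1},Zp_1p_2\Psi_k\rangle,\qquad\mathrm{II}_k=\langle q_1q_2\Psi_{k+2},W_{12}p_1p_2\Psi_k\rangle,\\
\mathrm{III}_k=\langle q_1q_2\Psi_{k+2},(W_{12}+b|\phi(x_1)|^2)p_1q_2\Psi_{k+1}\rangle.
\end{gather*}
All the sectors that appear here are sectors of $\Psi^\flat$.

For the first term,
\[
\|q_1p_2Zp_1p_2\|_{op}\le\|W*|\phi|^2+b|\phi|^2\|_{L^3}\|\phi\|_{L^6}.
\]
This tends to zero uniformly on $[0,T]$, by \eqref{eq:soft} and the compactness of $\{\phi(t):t\le T\}$ in $L^6$. So the terms $\mathrm I_k$ contribute $o(1)$ to \eqref{eq:three}.

For the other two terms, we use Lemma \ref{lem:sector}, the bound $\||W_{12}|^{1/2}p_1\|_{op}\le CA$, and $\|q_1\Psi_k\|^2=n\|\Psi_k\|^2$. They give
\[
|\mathrm{II}_k|+|\mathrm{III}_k|\le CA^2(n+N^{-1/4})\big(\|\Psi_k\|+\|\Psi_{k+1}\|\big)\|S_1\Psi_{k+2}\|.
\]
For large $N$ we have $N^{-1/4}\le n$. Summing over $k$ with the Cauchy--Schwarz inequality, \eqref{eq:orth} and \eqref{eq:flat}, we arrive at
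\[
\Big|\frac d{dt}\langle\Psi,m(\cN)\Psi\rangle\Big|\le A^2\Big(\frac{C_\Lambda}{\ln(\delta_1/\varepsilon)}+o(1)\Big).
\]
Since $A^2\in L^1(0,T)$, the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first approximate the data by vectors to which Theorem \ref{thm:count} applies.

\begin{lemma}\label{lem:data}
Assume (a)--(c). For each $\eta>0$ there are $\Lambda\ge1$ and symmetric vectors $\Psi=\Psi^{(N)}$ such that
\[
\|\Psi\|\le1,\qquad\|H\Psi\|\le\Lambda N,\qquad\limsup_{N\to\infty}\|\Psi-\psi_N(0)\|\le\eta.
\]
In Case II we can also arrange that $\Psi=\one(H\le\Lambda N)\Psi$.
\end{lemma}

\begin{proof}
Let $\Psi^0=\one(\sum_jS_j^2\le\Lambda_0N)\psi_N(0)$. By (c) and symmetry,
\[
\|\Psi^0-\psi_N(0)\|^2\le C/\Lambda_0,\qquad\|S_1S_2\Psi^0\|^2\le2\Lambda_0^2.
\]

In Case I, let $\Psi^1=\Pi_{\delta N/2-2}\Psi^0$, with $\cN=\cN_0$. By (b), $\|\Psi^1-\psi_N(0)\|\le C\Lambda_0^{-1/2}+o(1)$. By \eqref{eq:hardy} and \eqref{eq:B}, $e(\Psi^1)\le C\Lambda_0^2$. Put
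\[
\Psi=\big(1+iH/(\Lambda N)\big)^{-1}\Psi^1.
\]
Then $\|\Psi\|\le1$ and $\|H\Psi\|\le\Lambda N$. Since $\Psi^1-\Psi=iH\Psi/(\Lambda N)$, we have $\re\langle\Psi,\Psi^1-\Psi\rangle=0$. Theorem \ref{thm:energy} now gives
\[
\|\Psi^1-\Psi\|^2\le\frac{|\langle\Psi^1,H\Psi\rangle|}{\Lambda N}\le\frac C\Lambda\,e(\Psi^1)^{1/2}e(\Pi_{\delta N/2}\Psi)^{1/2}\le\frac{C\Lambda_0}{\sqrt\Lambda}.
\]

In Case II, recall that $r=N^{-20}$, and put
\[
\xi(x)=\min\Big(1,\frac{\ln_+(|x|/s)}{\ln(r/s)}\Big),\qquad\Psi^1=\Big(\min_{i<j}\xi_{ij}\Big)\Psi^0.
\]
Then $\Psi^1$ vanishes wherever some $v_{ij}$ is nonzero. Also $\|\nabla\xi\|_{L^2}^2=2\pi/\ln(r/s)\le C/N$. By \eqref{eq:hardy},
\[
\|\Psi^1-\Psi^0\|^2\le CN^2r^2\Lambda_0^2,\qquad\langle\Psi^1,H\Psi^1\rangle\le2\Lambda_0N+CN^2\|\nabla\xi\|_{L^2}^2\Lambda_0^2\le C\Lambda_0^2N.
\]
So $\Psi=\one(H\le\Lambda N)\Psi^1$ satisfies $\|\Psi-\Psi^1\|^2\le C\Lambda_0^2/\Lambda$.

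In both cases, choose first $\Lambda_0$ and then $\Lambda$ large.
\end{proof}

Let $\Psi$ be as in Lemma \ref{lem:data}, and let $\Psi(t)=e^{-itH}\Psi$. Then
\[
\limsup_{N\to\infty}\ \sup_{t\le T}\|\psi_N(t)-\Psi(t)\|\le\eta.
\]
In Case I this is unitarity. In Case II it follows from unitarity and Theorem \ref{thm:comp}. By (b), $\|\one(\cN_0>\varepsilon N)\Psi\|\le\eta+o(1)$ for every $\varepsilon>0$. Theorem \ref{thm:count} therefore gives
\[
\limsup_{N\to\infty}\ \sup_{t\le T}\|\one(\cN_t\ge\delta_1N)\psi_N(t)\|\le\eta+\Big(\eta^2+\frac{C_\Lambda}{\ln(\delta_1/\varepsilon)}\Big)^{1/2}.
\]
Letting first $\varepsilon\to0$ and then $\eta\to0$, we see that the left side is zero. Since $\delta_1$ can be arbitrarily small,
\[
\|q_1\psi_N(t)\|^2=N^{-1}\langle\psi_N(t),\cN_t\psi_N(t)\rangle\longrightarrow0
\]
uniformly on $[0,T]$. Finally,
\[
\Tr\big|\gamma_N^{(k)}-|\phi\rangle\langle\phi|^{\otimes k}\big|\le2\big(1-\|p_1\cdots p_k\psi_N\|^2\big)^{1/2}\le2\sqrt k\,\|q_1\psi_N\|.
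\]
This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{Remark on the Critical Scaling}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
Take $\kappa_j\downarrow\kappa_c$. The corresponding couplings are $b=-g_j$, with $g_j\to+\infty$. Let $\phi_j$ solve \eqref{eq:NLS} with this coupling, and put $u_j(\tau)=\phi_j(\tau/g_j)$. Then
\[
i\partial_\tau u_j=g_j^{-1}hu_j+|u_j|^2u_j,
\]
and $u_j$ is bounded in $L^4$ by conservation of energy. We claim that
\begin{equation}\label{eq:move}
c:=\liminf_{j\to\infty}\ \sup_{0\le\tau\le1}\Tr\big||u_j(\tau)\rangle\langle u_j(\tau)|-|\phi_0\rangle\langle\phi_0|\big|>0.
\end{equation}

Suppose not. Then along a subsequence, $u_j(\tau)$ converges to $\phi_0$ up to a phase, uniformly in $\tau\in[0,1]$. The convergence holds in $L^2$, and hence in $L^3$. The Schwartz function $\xi=|\phi_0|^2\phi_0-\|\phi_0\|_{L^4}^4\phi_0$ is nonzero and orthogonal to $\phi_0$. So $z_j=\langle\xi,u_j\rangle\langle u_j,\phi_0\rangle$ tends to zero uniformly. But the equation gives $z_j'\to-i\|\xi\|^2$ uniformly. This contradiction proves \eqref{eq:move}.

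For large $j$, choose $\tau_j\in[0,1]$ at which the trace norm in \eqref{eq:move} exceeds $c/2$. By Theorem \ref{thm:main}, there is an increasing sequence $N_j$ with the following property. For $R=e^{-\kappa_jN}$ and $N\ge N_j$, the marginal $\gamma_N^{(1)}(\tau_j/g_j)$ is within $c/4$ of $|u_j(\tau_j)\rangle\langle u_j(\tau_j)|$ in trace norm. It remains to set $R_N=e^{-\kappa_jN}$ and $t_N=\tau_j/g_j$ for $N_j\le N<N_{j+1}$.
\end{proof}

\end{document}
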